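\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Mct}{\mathcal M^{\mathrm{ct}}}
\newcommand{\irr}{\Delta_{\mathrm{irr}}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}

\begin{document}

\title[The integral cohomology of $\Mb_{1,n}$]{The integral cohomology of the moduli stack of stable pointed curves of genus one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the integral cohomology of $\Mb_{1,n}$ for all $n$. Its even part is spanned by boundary strata times powers of the Hodge class, so the integral Hodge conjecture holds for $\Mb_{1,n}$. There is no $p$-torsion for $p\ge5$. The odd part has no $3$-torsion, but it has $2$-torsion when $n\ge14$.

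This $2$-torsion gives counterexamples to the integral Hodge conjecture for the stacks $\Mb_{g,n}$ in every genus $g\ge2$. The proofs rest on the modular invariants of $SL_2(\Z)$.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the cohomology, with integer coefficients, of the moduli stack $\Mb_{1,n}$ of stable $n$-pointed curves of genus one. Two questions are considered: which primes occur in the torsion, and which classes are algebraic.

In genus zero the answer is due to Keel \cite{Keel}: the cohomology is free, lies in even degrees and is spanned by boundary strata. In genus one, Getzler \cite{Getzler} announced and Petersen \cite{Petersen} proved that the even \emph{rational} cohomology is spanned by strata. The present state of the rational Hodge conjecture for $\Mb_{g,n}$ is surveyed in \cite{Payne}. Integrally, the Chow ring of $\Mb_{1,n}$ has been computed for small $n$, up to $n=6$ by Battistella and Di Lorenzo \cite{BDL}. We know of no earlier answer to either question that holds for all $n$.

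We prove that the generation statement of Getzler and Petersen holds over $\Z$ once the Hodge class is allowed, and we determine which primes occur in the torsion, in even degrees and in odd degrees. As a consequence, the integral Hodge conjecture holds for all the stacks $\Mb_{g,n}$ of a given genus $g$ exactly when $g\le1$.

Petersen's proof uses mixed Hodge theory, which does not see torsion. Moreover the moduli stacks of curves of compact type in genus one have $p$-torsion for every prime $p$ (Remark \ref{r:ct}), so one cannot argue one stratum at a time. Our starting point is the method of Callegaro, Cohen and Salvetti \cite{CCS}. They read the torsion in the cohomology of $SL_2(\Z)$, with coefficients in symmetric powers, from Dickson's modular invariants \cite{Dickson}, and they treat the primes $2$ and $3$ through the amalgam $\Z_4*_{\Z_2}\Z_6$. We carry this over to tensor powers and ask which invariants extend across the cusp. An invariant that extends must vanish to high order along one rational line, hence along all of them, and this forces it to be algebraic. The Dickson invariant $ab(a+b)$ is also what produces the $2$-torsion in odd degree.

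At the cusp we replace weights by the Leray filtration of a torus fibration. This comparison is well known over $\mathbb Q$ (see \cite{Harder}), and such fibrations are used in \cite{AGZ} to study invariant cycles over $\Z$. Truncated direct images are used to control cycle classes in \cite{BE}. The reduction to curves with light markings follows \cite{Hassett,Kiem}.

Section \ref{s:tools} sets up the tools and Section \ref{s:results} states the results. Section \ref{s:inv} contains the invariant theory. Sections \ref{s:open} and \ref{s:cusp} treat the smooth elliptic curves and the cusp, and Section \ref{s:proofs} puts the two together. Section \ref{s:comp} compares the outcome with compact type and with higher genus. An appendix contains a lemma on strata.

\section{General results and main tools}\label{s:tools}

All stacks are quotient stacks over $\C$. Cohomology is that of the stack, that is, Borel equivariant cohomology, and Chow groups are those of \cite{EG}. A class is \emph{algebraic} if it lies in the image of the cycle map. The \emph{integral Hodge conjecture} for a smooth proper stack says that every integral class whose complexification has type $(j,j)$ is algebraic.

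We write $\Z_m=\Z/m\Z$, $\Gamma=SL_2(\Z)$, and $\mu=\Z_2$ for the centre of $\Gamma$. The coefficient ring $\Lambda$ is $\Z$ or $\F_p$. The Hodge class is $\lambda$. In $\Mb_{1,n}$ we have the divisor $\irr$ of curves with a non-separating node, its complement $\Mct_{1,n}$, and the divisors
$$j_S:\Delta_S=\Mb_{1,n-|S|+1}\times\Mb_{0,|S|+1}\hookrightarrow\Mb_{1,n},\qquad |S|\ge2.$$
A \emph{stratum} is the closure of the locus of curves with a given dual graph. The whole stack counts as a stratum.

The first tool is Hassett's stack $W=W_n$ of genus one curves with $n$ markings of weight $1/n$. Put $k=n-1$. The points of $W$ are smooth curves and cycles of rational curves, with smooth markings $x_0,\dots,x_k$. The markings may coincide, and each component carries at least one. The stack $W$ is smooth and proper. The contraction of rational tails $\rho:\Mb_{1,n}\to W$ is a composite of blow-ups along smooth loci where some markings coincide (\cite[Theorems 2.1, 4.1 and Remark 4.6]{Hassett}, \cite[\S3]{Kiem}).

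\begin{prop}\label{p:red}
The map $\rho^*$ is injective, and
$$H^*(\Mb_{1,n};\Lambda)=\rho^*H^*(W;\Lambda)+\sum_S j_{S*}H^*(\Delta_S;\Lambda).$$
\end{prop}

\begin{proof}
For each blow-up, pull-back is injective, and the cohomology is spanned by pull-backs and by Gysin images of classes $x$ on the exceptional divisor. That divisor pulls back on $\Mb_{1,n}$ to a divisor of the form $\sum m_S\Delta_S$. So the Gysin image of $x$ pulls back to $\sum m_S\,j_{S*}(x|_{\Delta_S})$.
\end{proof}

Let $D_{il}\subset W$ be the divisor $x_i=x_l$. Forgetting all markings except $x_0$ gives a map $W\to\Mb_{1,1}$. Let $\partial W$ be the fibre over the cusp and $W^\circ$ its complement. Then $W^\circ$ is the $k$-th fibre power of the universal elliptic curve. Hence, with $E=\R^2/\Z^2$,
$$H^*(W^\circ;\Lambda)=H^*_\Gamma(E^k;\Lambda).$$

The second tool is the amalgam $\Gamma=\Z_4*_{\mu}\Z_6$ \cite{Serre}, which gives exact sequences
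\begin{equation}\label{e:mv}
H^{i-1}(\mu;M)\to H^i(\Gamma;M)\to H^i(\Z_4;M)\oplus H^i(\Z_6;M).
\end{equation}

The third tool is a filtration on the cohomology of a fibre $[E^k/\mu]$. Write $E=S^1_a\times S^1_b$ and $V=H^1(E;\Lambda)=\Lambda a\oplus\Lambda b$. In the derived category of $\mu$-modules, the fixed point $0$ splits the cochains of a circle as $\Lambda\oplus\Lambda^-[-1]$, where $\Lambda^-$ is the sign module. Therefore
\begin{equation}\label{e:fibre}
H^q_\mu(E^k;\Lambda)=\bigoplus_{A,B\subset\{1,\dots,k\}}H^{q-|A|-|B|}\big(\mu;(\Lambda^-)^{\otimes(|A|+|B|)}\big)\,a_Ab_B .
\end{equation}
A class has \emph{weight $\le j$} if it involves only summands with $|A|\le j$. Let $S\in\Gamma$ be the element of order $4$ that exchanges the two circles up to sign. Let $T\in\Gamma$ act by $a\mapsto a+b$, $b\mapsto b$.

\begin{lem}\label{l:fibre}
Let $\Lambda=\Z$, or $\Lambda=\F_p$ with $p$ odd.
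\begin{enumerate}
\item Every summand of \eqref{e:fibre} vanishes when $q$ is odd.
\item Every class of degree $2j$ has the form $y_1+Sy_2$, with $y_1,y_2$ of weight $\le j$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $H^r(\mu;(\Lambda^-)^{\otimes s})$ is zero for $r+s$ odd. In degree $2j$ one of $|A|,|B|$ is at most $j$, and $S$ exchanges $A$ and $B$.
\end{proof}

\section{Main results}\label{s:results}

\begin{thm}\label{t:gen}
For every $n\ge1$, the group $H^{\ev}(\Mb_{1,n};\Z)$ is generated by the classes $\lambda^i[Z]$, where $i\ge0$ and $Z$ is a stratum. In particular the integral Hodge conjecture holds for $\Mb_{1,n}$.
\end{thm}

\begin{thm}\label{t:tors}
Let $n\ge1$.
\begin{enumerate}
\item For $p\ge5$, $H^*(\Mb_{1,n};\Z)$ has no $p$-torsion.
\item $H^{\odd}(\Mb_{1,n};\Z)$ has no $3$-torsion.
\item For $n\ge14$, $H^{15}(\Mb_{1,n};\Z)$ contains an element of order $2$.
\end{enumerate}
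\end{thm}

Theorem \ref{t:gen} and parts (1) and (2) of Theorem \ref{t:tors} are proved in Section \ref{ss:even}. Part (3) is proved in Section \ref{ss:two}. Both $2$ and $3$ occur in the even torsion for every $n$, because $H^*(\Mb_{1,1};\Z)=\Z[\lambda]/(24\lambda^2)$ is a direct summand.

\begin{cor}\label{c:lattice}
The ring $H^{\ev}(\Mb_{1,n};\Z[1/6])$ is the $\Z[1/6]$-span of the strata in rational cohomology. The intersection pairing on this span is perfect.
\end{cor}

\begin{thm}\label{t:genus}
If $g\ge2$ and $n\ge16$, then $H^{22}(\Mb_{g,n};\Z)$ contains a class of order $2$ that is not algebraic. Hence the integral Hodge conjecture holds for all the stacks $\Mb_{g,n}$ of genus $g$ if and only if $g\le1$.
\end{thm}

Corollary \ref{c:lattice} is proved in Section \ref{ss:even} and Theorem \ref{t:genus} in Section \ref{s:comp}.

\section{Tensor invariants for $SL_2(\Z)$}\label{s:inv}

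Let $\Gamma$ act diagonally on $\Lambda[a_0,b_0,\dots,a_m,b_m]$. The \emph{order} of a polynomial is the least total degree in the $b_i$ of its monomials. Order is additive on products. The invariants $\omega_{il}=a_ib_l-b_ia_l$ have order $1$.

Let $U(d,m,s)$ be the module of invariants of order $\ge s$ that are homogeneous of degree $d$ in $(a_0,b_0)$ and linear in each of the other $m$ pairs. For $d=0$ these are tensors in $V^{\otimes m}$. We put $U(-1,m,s)=0$.

The case $m=0$ is classical. An invariant divisible by $b_0^s$ is also divisible by $a_0^s$ and by $(a_0+b_0)^s$. So it is divisible by $\mathcal P^s$, where
$$\mathcal P=a_0b_0(a_0+b_0).$$
Modulo $2$, $\mathcal P$ is Dickson's invariant of degree $3$.

For $m\ge1$ let $\nu$ be the substitution $(a_m,b_m)\mapsto(a_0,b_0)$. A polynomial that is linear in $(a_m,b_m)$ and killed by $\nu$ is divisible by $\omega_{0m}$. This gives an exact sequence
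\begin{equation}\label{e:rec}
0\to U(d-1,m-1,s-1)\xrightarrow{\ \omega_{0m}\ }U(d,m,s)\xrightarrow{\ \nu\ }U(d+1,m-1,s).
\end{equation}

The next lemma is a variant of the first fundamental theorem in arbitrary characteristic \cite{DP}. The hypothesis on the order replaces invariance under the algebraic group.

\begin{lem}\label{l:fft}
If $d+m=2s$, then $U(d,m,s)$ is spanned by products of the $\omega_{il}$.
\end{lem}

\begin{proof}
We use induction on $m$. For $m=0$, a polynomial of degree $2s$ divisible by $\mathcal P^s$ is zero unless $s=0$.

Let $m\ge1$ and $u\in U(d,m,s)$. By induction $\nu(u)$ is a combination of products of $s$ factors $\omega_{il}$. Each product has a factor $\omega_{0l}$. Replacing one such factor by $\omega_{ml}$ lifts the product to $U(d,m,s)$. Subtract these lifts from $u$. By \eqref{e:rec} the remainder is $\omega_{0m}u'$, and induction applies to $u'$.
\end{proof}

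For the rest of this section $\Lambda=\F_2$. Let $Nf=\sum gf$, the sum being over $g\in SL_2(\F_2)$. The norms $Nf$ form an ideal $\mathfrak a$ in the ring of invariants. They have order $\ge1$, since $N$ has $1+T$ as a left factor. One checks that $\mathcal P=N(a_0^2b_0)$ and $\omega_{il}=N(a_ib_l)$.

\begin{lem}\label{l:norms}
We have $U(d,m,s)\subset\mathfrak a^s$. For $m,s\ge1$ the map $\nu$ in \eqref{e:rec} is onto.
\end{lem}

\begin{proof}
We may assume $s\ge1$. For $m=0$, an element of $U(d,0,s)$ is $\mathcal P^s$ times an invariant.

Let $m\ge1$. By induction $U(d+1,m-1,s)$ is spanned by products $Nf_1\cdots Nf_s$ of norms of multihomogeneous polynomials. In each product some $f_r$ has positive degree in $(a_0,b_0)$. Write $f_r=\nu(\tilde f_r)$, with $\tilde f_r$ multihomogeneous and linear in $(a_m,b_m)$. As $\nu$ commutes with $N$, the product lifts to $U(d,m,s)\cap\mathfrak a^s$. So $\nu$ is onto, even from this subspace. Its kernel lies in $\omega_{0m}\mathfrak a^{s-1}\subset\mathfrak a^s$ by induction.
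\end{proof}

Since $N1=0$, we obtain the following.

\begin{cor}\label{c:blocks}
Let $s\ge1$. An invariant of order $\ge s$ in $V^{\otimes m}$ is a sum of products $u_1\cdots u_s$. In each product the $u_r$ are invariant tensors on the blocks of a partition of $\{1,\dots,m\}$ into $s$ non-empty sets.\qed
\end{cor}

\begin{lem}\label{l:count}
Let $M=V^{\otimes13}$, and let $M_6\subset M$ consist of the tensors of order $\ge6$. Then $M^\Gamma+M_6^T\ne M^T$.
\end{lem}

\begin{proof}
Setting $a_i=1$ and $b_i=y_i$ identifies $M$ with $\F_2[y_1,\dots,y_{13}]/(y_i^2)$. The order filtration becomes the filtration by powers of the maximal ideal. The operator $T-1$ becomes multiplication by $\eta=\prod(1+y_i)-1$. We may replace the generator $y_1$ by $\eta$. Hence $M$ is free over $\F_2[\langle T\rangle]$, and $M^T$ has the basis $\eta\,y_A$, $A\subset\{2,\dots,13\}$, adapted to the filtration. So
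$$\dim M^T/M_6^T=\sum_{i=0}^4\binom{12}{i}=794.$$

The normal subgroup $\Z_3\subset SL_2(\F_2)$ acts on $V$ with the two primitive cube roots of unity as eigenvalues. Thus $\dim M^{\Z_3}=(2^{13}-2)/3$. This subspace is a direct summand of $M$ under $T$, so it is free over $\F_2[\langle T\rangle]$. Therefore $\dim M^\Gamma=(2^{13}-2)/6=1365$.

Finally $M^\Gamma\cap M_6^T=U(0,13,6)$. By Lemma \ref{l:norms}, for $m,s\ge1$,
$$\dim U(d,m,s)=\dim U(d+1,m-1,s)+\dim U(d-1,m-1,s-1).$$
Apply this $13$ times and keep the terms where the second alternative is taken exactly five times. Each of them ends at $U(3,0,1)=\F_2\mathcal P$. They are counted by the non-negative paths from $0$ to $3$ with $13$ steps $\pm1$, and there are $\binom{13}{5}-\binom{13}{4}=572$ of these. So the image of $M^\Gamma$ in $M^T/M_6^T$ has dimension at most $1365-572=793<794$.
\end{proof}

\section{Cohomology over the smooth elliptic curves}\label{s:open}

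Let $R\subset H^*(W^\circ;\Lambda)$ be the subalgebra generated by $\lambda$ and the $D_{il}$. A \emph{partial diagonal} is an intersection of some of the $D_{il}$. The normal bundle of $D_{il}$ in $W^\circ$ has class $-\lambda$. So $R$ is spanned by the classes $\lambda^r[\Delta]$, with $\Delta$ a partial diagonal.

For $1\le i\le k$ let $p_i$ forget $x_i$, and let $s_i$ be the section $x_i=x_0$. Put $D_i'=D_{0i}+\lambda$, so that $s_i^*D'_i=0$ and $p_{i*}D_i'=1$. The operators
$$e_i^0=p_i^*s_i^*,\qquad e_i^2=D_i'\cdot p_i^*p_{i*},\qquad e_i^1=1-e_i^0-e_i^2$$
are orthogonal idempotents, and they preserve $R$. They come from a splitting of the cochains of $E$ as $\Lambda\oplus V[-1]\oplus\Lambda[-2]$ in the derived category of $\Gamma$-modules. For every subgroup $G\subset\Gamma$ we obtain
\begin{equation}\label{e:dec}
H^q_G(E^k;\Lambda)=\bigoplus_{I\cap J=\emptyset}H^{q-|I|-2|J|}(G;V^{\otimes I})\cdot\prod_{i\in J}D_i',
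\end{equation}
compatibly with restriction. Up to sign, $\omega_{il}\in H^0(\Gamma;V\otimes V)$ equals $e_i^1e_l^1D_{il}$. Hence $\omega_{il}\in R$.

For $G=\mu$, the image of $e^1_i$ consists of the summands $a_i$ and $b_i$ of \eqref{e:fibre}, and $D_i'$ equals $\pm a_ib_i$ modulo these summands. Consequently:
\begin{equation}\label{e:wt}
\parbox{0.82\textwidth}{a class has weight $\le j$ if and only if, for all $I$ and $J$, its $(I,J)$-component involves only tensors of order $\ge|I|+|J|-j$.}
\end{equation}

\begin{lem}\label{l:ker}
Let $\Lambda=\Z$, or $\Lambda=\F_p$ with $p$ odd. Let $i,m\ge1$ with $i+m$ even, and put $M=V^{\otimes m}$. The kernel of $H^i(\Gamma;M)\to H^i(\mu;M)$ is zero for $m$ odd. For $m$ even it consists of multiples of $\lambda^{i/2}\omega_{12}\omega_{34}\cdots\omega_{m-1,m}$.
\end{lem}

\begin{proof}
We have $H^{i-1}(\mu;M)=0$, so the second map of \eqref{e:mv} is injective. As a $\Z_4$-module $V$ is induced from $\mu$, and so is $M$. Hence restriction from $\Z_4$ to $\mu$ is injective. The kernel we want therefore embeds in the $3$-primary part $H^i(\Z_3;M)^\mu$ of $H^i(\Z_6;M)$. This part vanishes for $m$ odd.

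After localizing at $3$, $V\otimes V$ is the sum of the line spanned by $\omega_{12}$ and of $\mathrm{Sym}^2V$. The latter is free over the group ring of $\Z_3$, with basis the orbit of $a^2$. So for $m$ even, $M$ is the sum of a projective module and the line spanned by $\omega=\omega_{12}\cdots\omega_{m-1,m}$. The class $4\lambda^{i/2}\omega$ lies in the kernel and generates $H^i(\Z_3;M)$.
\end{proof}

The ring $H^*_\mu(E^k;\F_2)$ is free over $H^*(\mu;\F_2)=\F_2[t]$ on the square-free monomials in the $a_i,b_i$, and $\lambda$ maps to $t^2$. On the fixed set $E[2]^k$, the classes $a_i,b_i$ restrict to $t$ times the coordinate functions. So a homogeneous class is determined by its degree and by a function $E[2]^k\to\F_2$. The operators $e_i^1$ are $\F_2[t]$-linear, so they act on these functions.

\begin{lem}\label{l:lift}
Let $\Lambda=\Z$, $|I|=m\ge1$ and $j\ge m-1$. Let $u\in(V/2)^{\otimes I}$ be $\Gamma$-invariant. Then $R$ contains a class of degree $2j$, in the summand $(I,\emptyset)$, whose function is $u$.
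\end{lem}

\begin{proof}
The group $\Gamma$ induces all permutations of the three non-zero points of $E[2]$. So the value of $u$ depends only on which of the points $x_i$, $i\in I\cup\{0\}$, coincide. Hence $u$ is a sum of indicator functions of partial diagonals $\Delta$ in these variables. The function of $\lambda^r[\Delta]$ is the indicator function of $\Delta$.

Apply $e=\prod_{i\in I}e_i^1$. It fixes $u$. It kills the only diagonal of codimension $m$, whose class is $\prod_{i\in I}(D_i'-\lambda)$. The other diagonals have codimension $c\le j$, and we take the sum of the classes $e(\lambda^{j-c}[\Delta])$.
\end{proof}

\begin{prop}\label{p:open}
Let $\Lambda=\Z$, or $\Lambda=\F_p$ with $p$ odd. If $\alpha\in H^{2j}(W^\circ;\Lambda)$ restricts to a class of weight $\le j$ in $H^{2j}_\mu(E^k;\Lambda)$, then $\alpha\in R$.
\end{prop}

\begin{proof}
By \eqref{e:dec} and \eqref{e:wt} we may assume that $\alpha\in H^i(\Gamma;V^{\otimes m})$ with $i+m=2j$, and that its restriction to $\mu$ has order $\ge s=m-j$. If $m=0$, then $\alpha$ is a multiple of $\lambda^j$, which generates $H^{2j}(\Gamma;\Lambda)$. If $i=0$, then $2s=m$ and Lemma \ref{l:fft} applies.

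Let $i,m\ge1$. For $\Lambda=\F_p$ we have $H^i(\mu;V^{\otimes m})=0$, and Lemma \ref{l:ker} finishes the proof. For $\Lambda=\Z$, reduction modulo $2$ identifies $H^i(\mu;V^{\otimes m})$ with $(V/2)^{\otimes m}$. The image $u$ of $\alpha$ is $\Gamma$-invariant and has order $\ge s$. By Lemma \ref{l:ker} it suffices to find a class of $R$, in the same summand and degree as $\alpha$, with image $u$.

If $s\le0$, Lemma \ref{l:lift} provides one. If $s\ge1$, Corollary \ref{c:blocks} writes $u$ as a sum of products $u_1\cdots u_s$ on blocks of sizes $m_1,\dots,m_s$. By Lemma \ref{l:lift}, $u_r$ comes from a class of $R$ of degree $2(m_r-1)$. The product of these classes has degree $2(m-s)=2j$, as required.
\end{proof}

\section{Cohomology near the cusp}\label{s:cusp}

In this section $\Lambda=\Z$, or $\Lambda=\F_p$ with $p$ odd.

The Tate curve $\C^*/q^\Z$ identifies a neighbourhood of $\partial W$ with $[X/\mu]$, where $X$ is a manifold over a disc $|q|<\varepsilon$. The manifold $X$ is given by Mumford's construction \cite{Mumford}. Triangulate $\R^k$ by the hyperplanes $y_i\in\Z$ and $y_i-y_l\in\Z$. The cone over this triangulation is the fan of a smooth toric variety, with torus coordinates $x_1,\dots,x_k,q$. Then $X$ is the quotient of the part $|q|<\varepsilon$ by the group $\Z^k$, which multiplies the $x_i$ by powers of $q$. The group $\mu$ inverts the $x_i$.

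To see this, note that a typical chart has coordinates
$$x_1,\quad x_2/x_1,\quad\dots,\quad x_k/x_{k-1},\quad q/x_k.$$
A point of the chart gives a marked curve with one node for each vanishing coordinate. The other coordinates are the ratios of consecutive markings on the same component. This defines a holomorphic bijection from the toric quotient to $X$.

The toric strata $O$ of the fibre $q=0$ correspond to the partitions of the markings into cyclically ordered blocks, and $\mu$ reverses the order. If $O$ is $\mu$-stable, it has coordinates $z_1,\dots,z_r$ that are ratios of markings on the same component. The group $\mu$ inverts them, and each divisor $z_l=1$ is cut out by a diagonal.

Dividing the toric variety by its compact torus gives a proper $\mu$-equivariant map
$$f:X\to K$$
to a manifold with corners. Locally on $K$ it is a product of copies of the map $|\cdot|:\C\to[0,\infty)$. The interior is $K^\circ=(S^1_b)^k\times(0,\varepsilon)$. The boundary $\partial K$ is compact. It is a finite union of open faces $e\cong\R^r$, and $f^{-1}(e)=e\times(S^1)^r$ is a stratum $O$.

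Put $F=Rf_*\Lambda$, with cohomology sheaves $F^s$ and canonical truncations $F_{\le j}$ and $F_{>j}$. From now on all cohomology on $K$ is $\mu$-equivariant. Cup product maps $F_{\le i}\otimes^L F_{\le j}$ to $F_{\le i+j}$.

Let $X^+\subset X$ be the locus where $q$ is real and positive. Then $X^+=(S^1_a)^k\times K^\circ$. Let $F_+$ be the derived direct image of $\Lambda$ from $X^+$ to $K^\circ$. We have $H^*(K^\circ;F_+)=H^*_\mu(E^k;\Lambda)$, and the cohomology of $(F_+)_{\le j}$ is the part of weight $\le j$. The monodromy around $q=0$ is $T^{\pm1}$.

\begin{lem}\label{l:van}
$H^i(K;F_{>j})=0$ for $i\le2j+1$. Hence every class in $H^{2j}_\mu(X;\Lambda)$ lifts to $H^{2j}(K;F_{\le j})$, and it restricts to a class of weight $\le j$ on $E^k$.
\end{lem}

\begin{proof}
The sheaves $F^s$ are locally constant on $K^\circ$, so shrinking $\varepsilon$ does not change the cohomology. Passing to the limit, we may replace $K$ by $\partial K$. Forget the $\mu$-action for a moment. On a face $e\cong\R^r$ the sheaf $F^s$ is constant, and it is zero if $s>r$. So $H^i_c(e;F^s)\neq0$ implies $i=r\ge s$. Therefore $H^i(\partial K;F^s)=0$ for $i<s$, and $F_{>j}$ has no cohomology below degree $2j+2$. The same then holds equivariantly.
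\end{proof}

Call a class on $W$ a \emph{cusp cycle} if it is a $\Lambda$-linear combination of classes coming from $CH_*(\partial W)$.

\begin{lem}\label{l:alg}
The image of $H^{2j}_{\partial K}(K;F_{\le j})\to H^{2j}(W;\Lambda)$ consists of cusp cycles.
\end{lem}

\begin{proof}
Let $\iota:e\to K$ be a boundary face, of dimension $r$ and codimension $c$. Near a point of $e$ we have $K=[0,\infty)^c\times\R^r$. There $F^s$ is a direct sum over the subsets $C\subset\{1,\dots,c\}$. The summand for $C$ is the constant sheaf $H^{s-|C|}((S^1)^r;\Lambda)$ on the set where the coordinates in $C$ are positive, extended by zero. The functor $\iota^!$ kills every summand except the one with $|C|=c$, which it places in degree $c$. Hence $\iota^!F_{\le j}=\tau_{\le j+c}\,\iota^!F$. The Thom isomorphism $\iota^!F=F|_e[-2c]$ now gives
\begin{equation}\label{e:thom}
\iota^!F_{\le j}=(F_{\le j-c}|_e)[-2c].
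\end{equation}
In particular $F_{\le c}$ has no local cohomology along faces of codimension greater than $c$. So the Thom class extends to a class $\theta_e$ of degree $2c$ with coefficients in $F_{\le c}$, supported on the closure of the orbit $\mu e$. Its image in $H^{2c}(W;\Lambda)$ is the class of the corresponding closed stratum, and \eqref{e:thom} is multiplication by $\theta_e$.

By Lemma \ref{l:van}, $\lambda$ and the $D_{il}$ lift to $H^2(K;F_{\le1})$. We claim that $H^{2j}_{\partial K}(K;F_{\le j})$ is spanned by products of the $\theta_e$ with monomials of degree $j-c$ in these lifts. This implies the lemma. Remove the orbits of faces from the support one at a time, by decreasing dimension. By \eqref{e:thom} it suffices to show that the monomials of degree $i=j-c$ span $H^{2i}(\mu e;F_{\le i})$. This is clear for $i\le0$, so let $i>0$.

If $e$ is not $\mu$-stable, the group is $H^{2i}$ of the truncation $\tau_{\le i}$ of the cochains of a torus, which is zero. If $e$ is $\mu$-stable, then as in \eqref{e:fibre} the group is
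$$\bigoplus_{A\subset\{1,\dots,r\},\ |A|\le i}H^{2i-|A|}\big(\mu;(\Lambda^-)^{\otimes|A|}\big)\ \subset\ H^{2i}_\mu(O;\Lambda).$$
Each summand is $0$ for $\Lambda=\F_p$ and $\Z_2$ for $\Lambda=\Z$. In the second case let $\delta_l=[z_l=1]+\lambda$. This class vanishes at the fixed point $z_l=1$ and not at $z_l=-1$. So it generates the summand $H^1(\mu;\Z^-)$ of $H^2_\mu(\C^*;\Z)$. Hence $\lambda^{i-|A|}\prod_{l\in A}\delta_l$ generates the summand indexed by $A$.
\end{proof}

Let $i_*:H^{2j-2}_\mu(E^k;\Lambda)\to H^{2j}(W;\Lambda)$ be the Gysin map of a fibre $[E^k/\mu]$ with $q>0$.

\begin{prop}\label{p:cusp}
\leavevmode
\begin{enumerate}
\item If $y\in H^{2j-2}_\mu(E^k;\Lambda)$ has weight $\le j-1$, then $i_*y$ is a cusp cycle.
\item A class in $H^{2j}(W;\Lambda)$ that vanishes on $W^\circ$ is the sum of a cusp cycle and a class $i_*y$.
\end{enumerate}
\end{prop}

\begin{proof}
The submanifold $X^+$ is closed and of real codimension one in $f^{-1}(K^\circ)$. It gives a Gysin map $\gamma:F_+[-1]\to F|_{K^\circ}$. Consider
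$$H^{2j-2}(K^\circ;F_+)\xrightarrow{\ \gamma\ }H^{2j-1}(K^\circ;F)\xrightarrow{\ \partial\ }H^{2j}_{\partial K}(K;F)\to H^{2j}(W;\Lambda).$$
This composite is $\pm i_*$, as one sees by sweeping a class on the fibre along the real segment from $q$ to $0$. The map $\gamma$ takes $(F_+)_{\le j-1}[-1]$ to $F_{\le j}$. So (1) follows from Lemma \ref{l:alg}.

A class as in (2) comes from some $x\in H^{2j}_{\partial K}(K;F)$. By Lemma \ref{l:alg} it suffices to find $y$ such that $x-\partial\gamma(y)$ maps to zero in $H^{2j}_{\partial K}(K;F_{>j})$. By Lemma \ref{l:van}, the map
$$\partial:H^{2j-1}(K^\circ;F_{>j})\to H^{2j}_{\partial K}(K;F_{>j})$$
is onto. So it remains to show that $\gamma:H^{2j-2}(K^\circ;F_+)\to H^{2j-1}(K^\circ;F_{>j})$ is onto.

Over $K^\circ$ the fibre of $f$ is $(S^1_a)^k\times S^1$. Thus $\gamma$ and restriction to $X^+$ give exact sequences of cohomology sheaves
$$0\to F_+^{s}\to F^{s+1}\to F_+^{s+1}\to0 .$$
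By Lemma \ref{l:fibre}(1), $H^r(K^\circ;F^s_+)=0$ when $r+s$ is odd. This has two consequences. The hypercohomology spectral sequence of $F_+$ degenerates at $E_2$. And $H^r(K^\circ;F_+^s)\to H^r(K^\circ;F^{s+1})$ is onto when $r+s$ is even. So in the total degree we need, $\gamma$ is onto on $E_2$, hence on $E_\infty$, hence on the abutment.
\end{proof}

\section{Cohomology of $\Mb_{1,n}$}\label{s:proofs}

\subsection{Even degrees and odd primes}\label{ss:even}

\begin{thm}\label{t:W}
Let $\Lambda=\Z$, or $\Lambda=\F_p$ with $p$ odd. Then $H^{\ev}(W;\Lambda)$ is spanned by cusp cycles and by polynomials in $\lambda$ and the $D_{il}$.
\end{thm}

\begin{proof}
Let $\alpha\in H^{2j}(W;\Lambda)$. By Lemma \ref{l:van}, its restriction to a fibre has weight $\le j$. By Proposition \ref{p:open} we may subtract a polynomial and assume that $\alpha$ vanishes on $W^\circ$. By Proposition \ref{p:cusp}(2) we may then assume that $\alpha=i_*y$.

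Write $y=y_1+Sy_2$ with $y_1,y_2$ of weight $\le j-1$, by Lemma \ref{l:fibre}(2). The map $i_*$ is invariant under $\Gamma$. Indeed $W^\circ=[(\mathbb H\times E^k)/\Gamma]$, and the inclusions of the fibres over the points of the upper half plane $\mathbb H$ are all homotopic. So $\alpha=i_*y_1+i_*y_2$, which is a cusp cycle by Proposition \ref{p:cusp}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gen} and of Theorem \ref{t:tors}(1), (2)]
Let $\Lambda$ be as in Theorem \ref{t:W}. We show by induction on $n$ that the classes $\lambda^i[Z]$ span $H^{\ev}(\Mb_{1,n};\Lambda)$, using Proposition \ref{p:red}.

By induction, Keel's theorem and the K\"unneth formula, the even classes coming from the $\Delta_S$ lie in this span. The generators in Theorem \ref{t:W} pull back to Chow classes on $\Mb_{1,n}$. On $\Mct_{1,n}$ the cusp cycles restrict to zero, and the $D_{il}$ restrict to combinations of the $\Delta_S$. So Lemma \ref{l:strata} places all these classes in the span. The case $\Lambda=\Z$ is Theorem \ref{t:gen}.

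For $\Lambda=\F_p$ we conclude that $H^{2j}(\Mb_{1,n};\Z)\to H^{2j}(\Mb_{1,n};\F_p)$ is onto. By the Bockstein sequence, $H^{2j+1}(\Mb_{1,n};\Z)$ has no $p$-torsion for $p$ odd.

The automorphism group of a stable pointed curve of genus one has order dividing $12$. So Poincar\'e duality holds over $\Z[1/6]$. For $p\ge5$ it pairs the $p$-torsion of $H^{2j}$ perfectly with that of $H^{2n-2j+1}$, which is zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:lattice}]
The class $12\lambda=[\irr]$ is supported on $\irr$, and $2\lambda$ vanishes on $\irr$. By Lemma \ref{l:strata}, after inverting $6$ each $\lambda^i[Z]$ is a combination of strata. Now apply Theorem \ref{t:gen}, Theorem \ref{t:tors}(1) and Poincar\'e duality.
\end{proof}

\subsection{$2$-torsion}\label{ss:two}

\begin{proof}[Proof of Theorem \ref{t:tors}(3)]
The forgetful maps have sections and $\rho^*$ is injective, so it suffices to treat $W=W_{14}$. We use integer coefficients. Let $X^*\subset X$ be the locus $q\ne0$. The Mayer--Vietoris sequence reads
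$$H^{14}(W^\circ)\oplus H^{14}_\mu(X)\to H^{14}_\mu(X^*)\xrightarrow{\ \delta\ }H^{15}(W).$$
By Lemma \ref{l:fibre}(1) and the Wang sequence, $H^{14}_\mu(X^*)=H^{14}_\mu(E^{13})^T$.

In \eqref{e:dec}, the summand of $H^{14}_\mu(E^{13})$ with $I=\{1,\dots,13\}$ is
$$H^1(\mu;V^{\otimes13})=(V/2)^{\otimes13}=M.$$
So $M^T$ is a direct summand of $H^{14}_\mu(X^*)$. The projection to it sends the image of $H^{14}(W^\circ)$ into $M^\Gamma$. By Lemma \ref{l:van} and \eqref{e:wt}, it sends the image of $H^{14}_\mu(X)$ into $M_6^T$. By Lemma \ref{l:count} there is some $u\in M^T$ outside $M^\Gamma+M_6^T$. Then $\delta u\ne0$ and $2\,\delta u=0$.
\end{proof}

\section{Comparisons with compact type and with higher genus}\label{s:comp}

\begin{rmk}\label{r:ct}
Theorem \ref{t:tors}(1) depends on the cusp. For an odd prime $p$ consider the invariant
$$u=\sum_{v\in V/p}v^{\otimes(3p-3)}.$$
Each monomial with $p-1$ letters $a$ and $2p-2$ letters $b$ occurs in $u$ with coefficient $1$. An integral invariant has equally many letters $a$ and $b$ in each monomial, since $\Gamma$ is Zariski dense in $SL_2$. So $u$ does not lift, and its Bockstein is a class of order $p$ in $H^1(\Gamma;V^{\otimes(3p-3)})$, with $\Lambda=\Z$. By \eqref{e:dec} it gives $p$-torsion in $H^{3p-2}(W_n^\circ;\Z)$ for $n\ge3p-2$. This torsion persists on the iterated blow-up $\Mct_{1,n}$.
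\end{rmk}

We turn to Theorem \ref{t:genus}. As in the examples of \cite{AH}, the obstruction is a torsion class, and as in \cite{BO} it lives on a product. We then push it forward from the boundary, as is done with rational classes in \cite{GP}.

\begin{lem}\label{l:prod}
$H^{18}(\Mb_{1,14}\times\Mb_{1,1};\Z)$ contains a non-algebraic class of order $2$.
\end{lem}

\begin{proof}
Put $Y=\Mb_{1,14}$. Since $\Mb_{1,1}=[(\mathbb A^2-0)/\mathbb G_m]$, the product is open in a vector bundle over $Y\times B\mathbb G_m$. So its Chow ring is generated by $CH^*(Y)$ and the class $\lambda$ of the second factor. Every algebraic class therefore lies in the image of $H^*(Y)\otimes H^*(\Mb_{1,1})$.

The K\"unneth sequence splits. In degree $18$ its quotient term contains
$$\mathrm{Tor}\big(H^{15}(Y),H^4(\Mb_{1,1})\big)=\mathrm{Tor}\big(H^{15}(Y),\Z_{24}\big).$$
This group has an element of order $2$ by Theorem \ref{t:tors}(3).
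\end{proof}

\begin{lem}\label{l:push}
Let $g,h\ge1$ and $n\ge2$. If $H^{2j}(\Mb_{g,n}\times\Mb_{h,1};\Z)$ contains a non-algebraic class $\alpha$ of order $2$, then so does $H^{2j+2}(\Mb_{g+h,n+1};\Z)$.
\end{lem}

\begin{proof}
Let $\xi:\Mb_{g,n}\times\Mb_{h,3}\to\Mb_{g+h,n+1}$ glue one marking of each factor. Both sides of the new node carry markings, so a stable curve has at most one node of this type. Thus $\xi$ embeds a smooth divisor, with normal class $-\psi-\psi'$.

Let $\phi:\Mb_{h,3}\to\Mb_{h,1}$ forget the two markings that are not glued. Let $\kappa:\Mb_{0,4}\times\Mb_{h,1}\to\Mb_{h,3}$ attach a rational tail carrying all three markings. We use the same letters for the products of these maps with $\Mb_{g,n}$. Then $\mathrm{pr}=\phi\kappa$ is the projection along $\Mb_{0,4}=\mathbb P^1$. The class $\kappa^*\psi'$ has degree $1$ on this line and $\kappa^*\psi$ has degree $0$. Hence
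$$\mathrm{pr}_*\,\kappa^*\xi^*(\xi_*\phi^*\alpha)=-\alpha .$$
The maps $\mathrm{pr}_*$, $\kappa^*$ and $\xi^*$ preserve algebraic classes. So $\xi_*\phi^*\alpha$ is not algebraic, and it has order $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:genus}]
Pull-back along a morphism with a section preserves non-algebraicity. Lemmas \ref{l:prod} and \ref{l:push} give a non-algebraic class of order $2$ in $H^{20}(\Mb_{2,15};\Z)$.

For $g\ge3$, pull it back to $\Mb_{2,15}\times\Mb_{g-2,1}$ and apply Lemma \ref{l:push} again. This gives the required class in $H^{22}(\Mb_{g,16};\Z)$. For $g=2$, push it forward along a section of $\Mb_{2,16}\to\Mb_{2,15}$. The forgetful map pushes the result back to the original class, so it is again non-algebraic. For $n>16$, pull back along forgetful maps.

Torsion classes are Hodge classes, so the conjecture fails for $g\ge2$. It holds for $g=0$ by \cite{Keel} and for $g=1$ by Theorem \ref{t:gen}.
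\end{proof}

Theorem \ref{t:genus} concerns the stacks, and says nothing about their coarse spaces or about the rational Hodge conjecture. In genus one we have not determined the isomorphism type of the $2$- and $3$-primary torsion, nor the least $n$ for which the odd cohomology has torsion.

\appendix

\section{Strata and Chow groups}

\begin{lem}\label{l:strata}
The group $CH_*(\irr)$ is generated by the classes $\lambda^i[Z]$ with $Z\subset\irr$ a stratum. If a class in $CH^*(\Mb_{1,n})$ restricts on $\Mct_{1,n}$ to a polynomial in $\lambda$ and the $\Delta_S$, then it is an integral combination of classes $\lambda^i[Z]$.
\end{lem}

\begin{proof}
Consider the locus of curves in $\irr$ with a fixed dual graph. If the cycle in the graph has length at least $3$, this locus is a product of spaces $\mathcal M_{0,r}$, so it is open in an affine space.

Otherwise it is the quotient of such a product by $\Z_2$. On each component of the cycle, put the two nodes of the cycle at $0,\infty$ and a third special point at $1$. The group sends the other special points $z$ to $1/z$, so it acts linearly in the coordinates $(z+1)/(z-1)$. It acts by $-1$ on the differential $dz/z$, which spans the Hodge line. So the locus is open in the quotient of a linear representation of $\Z_2$, and its Chow ring is generated by $\lambda$. The first assertion follows by excision.

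On $\Mct_{1,n}$, a divisor $\Delta_S$ that does not contain a stratum $Z$ either misses $Z$ or meets it transversally in a stratum. If it contains $Z$, it restricts to $-\psi-\psi'$, where $\psi,\psi'$ belong to the two branches of the node. Integrally, $\psi_i=\lambda+\sum_{S\ni i}\Delta_S$ in genus one, and $\psi_i$ is a sum of boundary divisors in genus zero. So on $\Mct_{1,n}$ every polynomial in $\lambda$ and the $\Delta_S$ is a combination of classes $\lambda^i[Z]$. The second assertion now follows from the first by excision.
\end{proof}

\end{document}
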